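\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{girthconj}{Girth Conjecture}

\newcommand{\bd}{\partial}
\newcommand{\hh}{\widetilde{H}}
\newcommand{\ts}{\widetilde{\Sigma}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Girth Conjecture in Large Distance]{The Girth Conjecture for Heegaard Splittings of Large Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Jerdonek's Girth Conjecture for all Heegaard splittings whose distance exceeds a universal constant. The constant does not depend on the genus. For these splittings, no relator is simpler than the simplest boundary of an embedded disc. We deduce a Freiheitssatz: every proper free factor of the handlebody group injects into the group of the $3$-manifold. The proof is combinatorial. It also shows, without geometrization, that this group is infinite and word-hyperbolic.
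\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M=H\cup H'$ be a Heegaard splitting of a closed orientable $3$-manifold. Let $\Sigma=\bd H$ have genus $g\geq 2$, and let $F=\pi_1(H)$. A \emph{relator} is a nontrivial element of the kernel of $F\to\pi_1(M)$. A \emph{meridian} of a handlebody is the boundary of an essential embedded disc. The meridians of $H'$ normally generate the kernel. Can a product of their conjugates cancel down to something simpler than every one of them? We show that it cannot, once the splitting has large distance.

We measure simplicity by Jerdonek's notion of girth \cite{Je}. Let $w\in F$, and let $D$ be an essential disc in $H$. Write $w\wedge D$ for the least number of points in which a loop freely homotopic to $w$ meets $D$. The \emph{girth} of $w$ is the minimum of $w\wedge D$ over all $D$. The \emph{algebraic girth} of the splitting is the least girth of a relator. The \emph{geometric girth} is the least intersection number of a meridian of $H$ with a meridian of $H'$. We denote it $n_0$.

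\begin{girthconj}[\cite{Je}]
Suppose a closed curve $\gamma$ in $\Sigma$ contracts in $H'$ and is neither trivial nor a proper power in $F$. Then some meridian of $H'$ has girth at most that of $\gamma$.
\end{girthconj}

Jerdonek shows that this amounts to the equality of the two girths, apart from genus two splittings of spherical manifolds. When $\pi_1(M)$ is finite, it is equivalent to the spherical space form conjecture. He proves it for reducible splittings and for splittings of algebraic girth one. He reports it for solvmanifolds and some genus two hyperbolic manifolds. His main theorem treats curves that are confined to a subsurface.

The \emph{distance} of the splitting is the distance in the curve graph of $\Sigma$ between the meridians of $H$ and those of $H'$ \cite{He}.

\begin{mainthm}
There is a universal constant $d_0$ with the following property. Let $H\cup H'$ be a Heegaard splitting of any genus $g\geq2$ and of distance at least $d_0$. Then every relator has girth at least $n_0$. Consequently the algebraic and geometric girths are equal, and the Girth Conjecture holds for $H\cup H'$.
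\end{mainthm}

The last sentence follows from the one before it, because a meridian of $H'$ that realizes $n_0$ is a relator of girth at most $n_0$. Large distance is the typical case. In each genus, the distance of a random splitting tends to infinity with the length of the random walk \cite{Ma}.

We also prove an approximate statement that holds one disc at a time.

\begin{theorem}\label{one disc}
There is a universal constant $C$ with the following property. Let $0<\eps<1/2$, and let $H\cup H'$ have distance at least $C\log(1/\eps)$. Let $D$ be an essential disc in $H$. Then $H'$ has a meridian $\beta$ such that $w\wedge D\geq(1-\eps)\,(\beta\wedge D)$ for every relator $w$.
\end{theorem}

Here are two consequences. The first is an analogue, for presentations coming from Heegaard splittings, of Magnus's Freiheitssatz for one-relator groups.

\begin{corollary}\label{frei}
Let $H\cup H'$ have distance $d\geq d_0$. Then every proper free factor of $F$ injects into $\pi_1(M)$. In fact, if a relator is written as a cyclically reduced word in any basis of $F$, then each basis element occurs, with exponent $\pm1$, at least $2^{(d-2)/2}$ times.
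\end{corollary}

\begin{proof}
Every basis of $F$ is dual to a system of discs in $H$, up to conjugation \cite[Section 3]{Je}. The number of occurrences of a basis element in $w$ is $w\wedge D$, where $D$ is the dual disc. This is at least $n_0$ by the Main Theorem. Finally, $n_0\geq 2^{(d-2)/2}$ by Lemma~\ref{distance}.
\end{proof}

\begin{corollary}\label{hyperbolic}
Let $H\cup H'$ have distance at least $d_0$. Then $\pi_1(M)$ is infinite and word-hyperbolic.
\end{corollary}

Only the proof of Corollary~\ref{hyperbolic} is new. The statement holds in distance at least three by \cite{He} and Perelman's geometrization theorem. Hamenst\"adt and J\"ackel \cite{HJ} construct a hyperbolic metric without the Ricci flow when the distance exceeds a non-effective function of the genus. Their work follows that of Feller, Sisto and Viaggi \cite{FSV} on random splittings. Our proof gives no metric, but its threshold is effective and is the same in every genus.

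The closest predecessor of Corollary~\ref{frei} that we know is due to Namazi and Souto \cite{NS}. They glue by powers of a generic pseudo-Anosov map. They show that a fixed finitely generated subgroup of infinite index in $F$ injects for all high powers. Corollary~\ref{frei} treats all free factors at once and assumes only a bound on distance.

Our proof follows the pattern of small cancellation theory \cite{LS}. That theory does not apply directly, because strands of a meridian run parallel on $\Sigma$ for long stretches. We show that parallel strands are the only source of long cancellation. This is a combinatorial relative of Thurston's uniform injectivity theorem \cite{Th}. We then control the parallel strands by choosing a null-homotopy of least weight.

We have not computed $d_0$, and we make no claim about splittings of small distance.

\begin{question}
What is the least possible $d_0$? Does Theorem~\ref{one disc} hold with $\eps=0$ in large distance?
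\end{question}

Section~\ref{trees} collects facts about curves and trees. In Section~\ref{ladders} we study a shortest meridian, and in Section~\ref{overlaps} we compare it with an arbitrary disc. Section~\ref{scales} brings in the distance of the splitting. In Section~\ref{maintheorem} we prove the Main Theorem, Theorem~\ref{one disc} and Corollary~\ref{hyperbolic}. All three rest on one estimate, Lemma~\ref{main lemma}, whose proof we leave to Section~\ref{mainlemma}.

\section{Curves, Discs, and Trees}\label{trees}

In this section we fix conventions and record four lemmas. The notation $O(\cdot)$ always hides an absolute constant. In particular, that constant does not depend on $g$ or on the parameter $K$ introduced in Section~\ref{ladders}.

A \emph{multicurve} is a disjoint union of essential simple closed curves in $\Sigma$. We allow parallel components. Only finitely many multicurves will be in play. We make them geodesic for a hyperbolic metric and then perturb them into general position. A \emph{line} of a multicurve is a lift of a component to the universal cover $\ts$. Two lines cross at most once. A path or closed curve is \emph{taut} if its lifts to $\ts$ cross each line at most once. Every path is homotopic rel endpoints to a taut path, and every essential closed curve is homotopic to a taut one. These homotopies do not increase the intersection with any of our multicurves.

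Let $\hh$ be the universal cover of $H$, and let $S=\bd\hh$. Then $S$ is a planar surface that covers $\Sigma$ with deck group $F$. The first lemma is a quantitative Loop Theorem. See \cite[Lemma 4.2]{Je} and the remark that follows it.

\begin{lemma}\label{loop}
Let $\mu$ be a multicurve. Suppose an essential closed curve in $\Sigma$ contracts in $H$ and meets $\mu$ in $k$ points. Then some meridian of $H$ meets $\mu$ in at most $k$ points.
\end{lemma}

A \emph{bicorn} is a simple closed curve made of one arc from each of two curves in minimal position \cite{PS}. Bicorns are essential. We bound their intersection numbers by counting components: if two simple closed curves meet in $k$ disjoint points and arcs, then their intersection number is at most $k$. Write $i(a,b)$ for intersection number and $d(a,b)$ for distance in the curve graph.

\begin{lemma}\label{distance}
Let $a$ and $b$ be essential simple closed curves with $i(a,b)>0$. Then $d(a,b)\leq 2+2\log_2 i(a,b)$. If $i(a,b)\leq gk$ with $k\geq2$, then $d(a,b)=O(\log k)$.
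\end{lemma}

\begin{proof}
The first bound is \cite[Lemma 2.1]{He}. The second is a form of an observation of Aougab \cite{Ao} and Bowditch \cite{Bo}. Two curves that meet at most $2g-2$ times do not fill $\Sigma$, so their distance is at most two. Thus we may choose an arc of $b$ that meets $a$ in exactly $2g-2$ points. These points cut $a$ into $2g-2$ arcs. One of them has at most $gk/(2g-2)\leq k$ points of $b$ in its interior. Close it up along the chosen arc of $b$ to get a bicorn $c$. Then $i(a,c)\leq 2g-2$ and $i(c,b)\leq k+1$.
\end{proof}

Let $D$ be an essential disc in $H$. Let $T$ be the tree dual to the lifts of $D$ to $\hh$. The group $F$ acts on $T$ without inversions, and it acts freely and transitively on the edges. The translation length of $w$ on $T$ is $w\wedge D$.

Consider an equivariant map $f:S\to T$ transverse to the midpoints of the edges. The preimage of the midpoints projects to a closed $1$-manifold $B$ in $\Sigma$. Each component of $B$ contracts in $H$, since edge stabilizers are trivial. Components that bound discs in $\Sigma$ can be removed by a homotopy of $f$. When there are none, we call $f$ a \emph{model} for $D$. Then $B$ is a nonempty multicurve made of meridians. We isotope it into the position described above.

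Let $p$ be a path in $S$ with endpoints $p^-$ and $p^+$. We write $[p]$ for the geodesic in $T$ from $f(p^-)$ to $f(p^+)$. The next lemma is a version of bounded cancellation \cite{Co}.

\begin{lemma}\label{bcc}
Let $f$ be a model for $D$, and suppose $B$ has $k$ components. Any two points of $S$ are joined by a path $p$ such that $f(p)$ lies within $k+1$ of $[p]$.
\end{lemma}

\begin{proof}
Let $T_B$ be the tree dual to the lifts of $B$ to $S$. Then $f$ induces an equivariant map $T_B\to T$ that takes edges to edges. Choose $p$ to trace out a geodesic in $T_B$. It suffices to show that the image in $T$ of a geodesic lies within $k$ of the geodesic with the same endpoints.

We induct on the number $k$ of edge orbits. If the map is not injective, then two adjacent edges have the same image. They lie in different orbits, since $F$ acts freely on the edges of $T$. Fold them together equivariantly \cite{St}. This gives a tree with $k-1$ edge orbits through which the map factors. The fold identifies only adjacent edges. So it carries each geodesic into the $1$-neighborhood of the geodesic with the same endpoints.
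\end{proof}

The last lemma is the surgery used in the second proof of \cite[Lemma 4.1]{Je}.

\begin{lemma}\label{tight}
Let $\beta$ be an essential simple closed curve in $\Sigma$. Let $f$ be a model for $D$ that minimizes $|B\cap\beta|$. Then the lifts of $\beta$ do not backtrack under $f$, and $|B\cap\beta|=\beta\wedge D$.
\end{lemma}

\begin{proof}
A backtracking is an arc of $\beta-B$ whose lifts have both ends mapped to a single midpoint. Homotope $f$ equivariantly near these lifts so as to push their images across that midpoint. This surgers $B$ along the arc and removes two points of $B\cap\beta$.
\end{proof}

\section{Ladders and Grids}\label{ladders}

In this section we study pairs of paths that cross the same lifts of a shortest meridian. We show that they tend to run parallel in $\Sigma$. Later we apply the results to both $H$ and $H'$.

Let $\mu$ be a multicurve. In this section and the next, the \emph{length} $|p|$ of a path is the number of times it meets $\mu$. Let $E$ be a shortest meridian of $H$, and let $m=|E|$. Fix an integer $K\geq100$. Let $\kappa$ be the least length of an essential closed curve in $\Sigma$ that meets $E$ at most $K$ times. Then $\kappa\leq m$. We assume $\kappa>0$.

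A \emph{circle} is a lift of $E$ to $S$. We use four facts.
\begin{enumerate}
\item[(C1)] A closed curve in $S$ of length less than $m$ contracts in $S$.
\item[(C2)] A path in $S$ between two points of a circle is at least as long as the shorter arc of the circle between them.
\item[(C3)] A taut path in $S$ of length less than $m/2$ meets each circle at most once.
\item[(C4)] No circle can be homotoped in $S$ into another circle.
\end{enumerate}
Fact (C1) is Lemma~\ref{loop}. For (C2), the path forms an essential closed curve with at least one of the two arcs, and (C1) applies to that curve. For (C3), a subpath returning to a circle would form a contractible curve with the shorter arc. Its lift to $\ts$ would then meet a line twice. Fact (C4) holds because distinct circles are distinct simple closed geodesics.

Let $C_0,\dots,C_r$ be distinct circles. A \emph{ladder} $L$ with $r$ \emph{steps} is a pair of paths $p$ and $q$ in $S$, called its \emph{sides}. Each side starts on $C_0$, crosses $C_1,\dots,C_{r-1}$ once each in order, and ends on $C_r$. It meets circles nowhere else. Let $x_j$ and $y_j$ be the points where $p$ and $q$ meet $C_j$. The $j$th \emph{rung} is a shortest arc of $C_j$ from $x_j$ to $y_j$. Let $\delta_j$ be its length. The length of the ladder is $|L|=|p|+|q|$. By (C2), the lengths of two rungs differ by at most the length of the part of $L$ between them.

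We call $L$ \emph{thin} if $\delta_j+|L|<m/2$ for some $j$. Then every rung is shorter than $m/2$. Also, each quadrilateral formed by two rungs and the sides has length at most $2\delta_j+2|L|<m$. By (C1), a thin ladder lifts to $\ts$ together with its rungs.

\begin{lemma}\label{five}
Let $L$ be a ladder with at least five steps and $|L|\leq\kappa/100$. Then some rung is shorter than $m/2-\kappa/50$. In particular, $L$ is thin.
\end{lemma}

\begin{proof}
Let $\eps=\kappa/100$. Suppose every rung has length at least $m/2-2\eps$. Among the first five steps, three leave $E$ on the same side. Translate these three so that they start on a single circle $C$. Use length to regard $C$ as a circle of circumference $m$.

Suppose two of the three steps start at $x_j$ and $x_k$. The part of $p$ from $x_j$ to $x_k$ closes up along $E$ to a curve that is nontrivial in $F$ and meets $E$ at most four times. This curve has length at least $\kappa$. So the three starting points are at least $99\eps$ apart on $C$. Hence two of them, $x$ and $x'$, are at least $49\eps$ from being antipodal. The other ends $y$ and $y'$ of their rungs are within $2\eps$ of their antipodes. Therefore the pair $x,y$ links the pair $x',y'$. The four points cut $C$ into arcs whose lengths lie between $45\eps$ and $m/2-45\eps$.

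The two steps end on circles $C_1$ and $C_1'$. There are two cases.

\textbf{Case 1: $C_1\neq C_1'$.} Join $x$ to $y$ using the sides of the first step and an arc of $C_1$. Join $x'$ to $y'$ in the same way through $C_1'$. These paths lie on the same side of $C$ in the planar surface $S$, so they meet. They cannot meet on $C_1$ or $C_1'$. So a path of length at most $\eps$ runs from $\{x,y\}$ to $\{x',y'\}$. This contradicts (C2).

\textbf{Case 2: $C_1=C_1'$.} Let $I$ be one of the four arcs of $C$. Follow the sides from its endpoints to $C_1$. By (C2), the points we reach are joined by an arc of $C_1$ of length at most $|I|+\eps$. The resulting quadrilateral has length at most $2|I|+2\eps<m$, so it contracts. Together the four quadrilaterals homotope $C$ into $C_1$. This contradicts (C4).
\end{proof}

An $r\times\delta$ \emph{grid} consists of $r$ lines of $E$ and $\delta$ lines of $\mu$, with each of the former crossing each of the latter.

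\begin{lemma}\label{grid}
Suppose there is an $r\times\delta$ grid with $r\geq2$ and $\delta\geq 2m/K$. Then $\delta\leq m/2$, and
\[
r=O\left(\frac m\delta\Big(1+\frac{m/2-\delta}{\kappa}\Big)\right).
\]
\end{lemma}

\begin{proof}
We first show that two lines of $E$ are crossed by at most $m/2$ common lines of $\mu$. Otherwise they are crossed by $\delta'$ consecutive common lines, where $m/2<\delta'\leq m$. Join them by two paths of length zero that run just outside the two extreme common lines. By (C3), our two lines of $E$ cover distinct circles. The two paths and the complementary arcs of these circles form a closed curve of length $2(m-\delta')<m$. It contracts, so the circles are homotopic. This contradicts (C4).

Now add to the grid every line of $E$ or $\mu$ that passes through its outer quadrilateral. The result is still a grid, and it suffices to prove the bound for it. Let $e_1,\dots,e_r$ be its lines of $E$ in order. Give each the transverse orientation pointing toward increasing index.

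Each $e_j$ carries $\delta$ crossing points of the grid. In $\Sigma$ there are only $2m$ pairs consisting of a point of $E\cap\mu$ and a transverse orientation of $E$. So either $r\leq 2m/\delta+1$ and we are done, or two crossing points of the grid give the same pair and lie on lines $e_j$ and $e_{j+a}$ with $1\leq a\leq 2m/\delta\leq K$. Let $\phi$ be the deck transformation that carries the first point to the second. It preserves the orientation of $\ts$, so it acts on the grid as a translation. It takes $e_i$ to $e_{i+a}$ whenever both are defined, and it shifts the lines of $\mu$ by some $s$ with $|s|<\delta$.

The element $\phi$ is represented by a closed curve that meets $E$ in $a$ points and has length $|s|$. Thus $|s|\geq\kappa$. Let $k=\lfloor (r-2)/a\rfloor$. For $0\leq i\leq k$, apply $\phi^{-i}$ to the part of the grid between $e_{1+ia}$ and $e_{2+ia}$. We find that $e_1$ and $e_2$ are crossed by at least $\delta+k|s|$ common lines of $\mu$. By the first paragraph, $k\leq(m/2-\delta)/\kappa$. The bound on $r$ follows.
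\end{proof}

\begin{lemma}\label{long}
Let $L$ be a ladder with $|L|\leq m/10$. If $L$ is not thin, then it has $O(m/\kappa)$ steps.
\end{lemma}

\begin{proof}
Let $\Delta_j=m/2-\delta_j$. Since $L$ is not thin, $\Delta_j\leq m/10$ for every $j$.

Starting at rung $j$, take as many steps as possible with total length less than $\Delta_j$. If there are any, they form a thin ladder. Lift it to $\ts$. At least $m/2-2\Delta_j\geq 3m/10$ of the lines of $\mu$ that cross its first rung miss its sides. These lines cross every rung. By Lemma~\ref{grid}, we took $O(1+\Delta_j/\kappa)$ steps. Add five more steps and call the result a \emph{block}.

The block has length at least $\Delta_j$. It also has length at least $\kappa/100$. For otherwise $\Delta_j<\kappa/100$, so every rung $i$ of the block has $\Delta_i<\kappa/50$, against Lemma~\ref{five}. Hence a block of length $\lambda$ has $O(\lambda/\kappa)$ steps.

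Cut $L$ into consecutive blocks. These have $O(m/\kappa)$ steps in all. The incomplete block at the end has $O(1+m/\kappa)$ steps.
\end{proof}

\section{Overlaps in the Tree}\label{overlaps}

In the previous section we worked with a shortest meridian. The disc $D$ in the definition of girth may be much more complicated. In this section we show that a long overlap in the tree of $D$ still comes from a thin ladder.

We keep the notation of Section~\ref{ladders}. Let $f:S\to T$ be a model for $D$ with multicurve $B$. Let $\rho=|B|/\kappa$. Each component of $B$ has length at least $m\geq\kappa$. So $\rho\geq1$, and $B$ has at most $\rho$ components.

\begin{lemma}\label{coarse}
There is a number $R=O(\rho)$ with the following properties.
\begin{enumerate}
\item[(a)] If $C$ is a circle, then $f(C)$ has diameter at most $R$.
\item[(b)] If a path $p$ in $S$ crosses no circle and $|p|\leq\kappa/2$, then $[p]$ has length at most $R$.
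\item[(c)] If a circle $C$ separates $z$ from $z'$, then $f(C)$ lies within $R$ of the geodesic from $f(z)$ to $f(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (c) follows from (a) and Lemma~\ref{bcc}. We prove (a) and (b) together.

Span $B$ by disjoint discs. Span $E$ by a disc that meets them only in arcs. The arcs cut the discs of $B$ into polygons, which form the vertices of a forest. The length of a polygon is the length of the part of its boundary in $\Sigma$. By (C1) and (C3), a polygon of valence at most one has length at least $m/2$. So there are $O(\rho)$ of these. It follows that the polygons of valence three or more have total valence $O(\rho)$, and that the polygons of valence two form $O(\rho)$ chains.

Divide the chains into $O(\rho)$ groups of consecutive polygons, each of which is a single polygon or has length at most $\kappa/100$. Call a group of five or more polygons a \emph{band}. By (C3), a band lifts to a ladder. By Lemma~\ref{five}, this ladder is thin. The part of $B$ outside the bands can be cut into $O(\rho)$ arcs that do not cross $E$ and have length less than $\kappa/2$. Call these the \emph{short arcs}.

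Each step of a band bounds a rectangle in $\ts$. We claim that the rectangles of one band project to $\Sigma$ with disjoint embedded interiors. Consider two of its rungs as arcs of $E$. Their endpoints are unlinked, being joined by disjoint arcs in the disc spanning $E$. They do not cover $E$, since each is shorter than $m/2$. They are not nested, since they contain the same number of points of $B$. Indeed, in $\ts$ both are crossed by exactly those lines of $B$ that separate the two sides of the band. So the rungs are disjoint. Each rectangle is a row of faces of $B\cup E$, and each such face has an edge on both of its rungs. The claim follows.

Now let $p$ be a path in $S$ that crosses no circle. Suppose a lift of a component of $B$ separates $p^-$ from $p^+$. Then $p$ crosses it an odd number of times. So either $p$ crosses a lifted short arc of this lift, or it crosses the two sides of one of its rectangles an odd number of times in total. In the second case that rectangle contains an endpoint of $p$. By the claim, the second case occurs for at most two lifts per band. To bound the length of $[p]$ by $O(\rho)$, it therefore suffices to show that $p$ meets at most two lifts of each short arc.

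For (a), take $p$ to run alongside an arc of $C$. Its projection meets a short arc only near the two ends of that short arc. For (b), suppose $p$ meets two lifts of the same short arc. Then part of $p$ closes up along the short arc to a curve that is nontrivial in $F$. This curve is disjoint from $E$ and shorter than $\kappa$, which is impossible.
\end{proof}

\begin{lemma}\label{overlap}
Let $p$ and $q$ be taut paths in $S$ of length at most $\kappa/200$. Suppose $[p]$ and $[q]$ traverse a common segment of length $k$ in the same direction. Then either $k=O(\rho)$, or $p$ and $q$ contain the sides of a thin ladder. In the second case, lift the ladder to $\ts$. Then at least $k-O(\rho)$ lines of $B$ separate its first rung from its last.
\end{lemma}

\begin{proof}
Let $\sigma$ be the common segment, and let $\pi:T\to\sigma$ be the nearest point projection. By (C3), each of $p$ and $q$ meets each circle at most once. Call a circle $C$ crossed by $p$ \emph{inner} if $\pi f(C)$ contains a point more than $R$ from both ends of $\sigma$.

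The geodesic from $f(p^-)$ to $f(q^-)$ projects to the initial point of $\sigma$. By Lemma~\ref{coarse}(c), an inner circle cannot separate $p^-$ from $q^-$. Likewise it cannot separate $p^+$ from $q^+$. So $q$ crosses every inner circle, in the same direction as $p$.

List the circles crossed by $p$ in order. By Lemma~\ref{coarse}(a) and (b), their images under $\pi f$ pass from one end of $\sigma$ to the other in jumps of size $O(R)$. Assume $k$ is a sufficiently large multiple of $R$. Then there are at least six inner circles. The first, $C$, projects within $O(R)$ of the initial point of $\sigma$. The last, $C'$, projects within $O(R)$ of the terminal point. Between $C$ and $C'$, both $p$ and $q$ cross exactly the circles that separate $C$ from $C'$. So they form a ladder with at least five steps. It is thin by Lemma~\ref{five}.

At least $k-O(R)$ edge midpoints of $T$ separate $f(C)$ from $f(C')$. For each of them, the lift of the side in $p$ crosses a line of $B$ that maps to that midpoint. It does so only once, since $p$ is taut. This line misses the first and last rungs, which map into $f(C)$ and $f(C')$. So it separates them.
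\end{proof}

\section{Height, Width, and Distance}\label{scales}

In this section we use the distance of the splitting to choose a weight for paths in $\Sigma$. The notation introduced here stays in force for the rest of the paper.

Fix an essential disc $D$ in $H$ and an integer $K\geq100$. Choose a model $f$ for $D$ and a meridian $\beta$ of $H'$ that together minimize
\[
n=|B\cap\beta|.
\]
Then $n\geq n_0$, and $n=\beta\wedge D$ by Lemma~\ref{tight}. Define the \emph{height} and \emph{width} of a path $p$ by
\[
h(p)=|p\cap B|,\qquad t(p)=|p\cap\beta|.
\]
We apply Section~\ref{ladders} on both sides of $\Sigma$.

For $H$ we take $\mu=\beta$, so that length means width. Let $E$ be a meridian of $H$ of least width. Then $\kappa$ is the least width of an essential closed curve that meets $E$ at most $K$ times. The constant of Section~\ref{overlaps} is $\rho=n/\kappa$.

For $H'$ we take $\mu=B$, so that length means height. By our choice, $\beta$ is a shortest meridian of $H'$, and its length is $n$. Let $\kappa'$ be the least height of an essential closed curve that meets $\beta$ at most $K$ times.

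Both $\kappa$ and $\kappa'$ are at most $n$. The next lemma is the only place where we need the distance to be more than three. Its proof uses the disc surgeries of Masur and Minsky \cite{MM}, viewed as bicorns in the manner of Vokes \cite{Vo}.

\begin{lemma}\label{product}
If $\kappa\kappa'\leq K^3gn$, then the splitting has distance $O(\log K)$.
\end{lemma}

\begin{proof}
Let $e$ and $a$ be curves that realize $\kappa$ and $\kappa'$. We may assume they are simple, since an essential closed curve contains an essential simple loop. If $a$ misses a component of $B$, then we are done by Lemma~\ref{distance}. Otherwise $a$ cuts $B$ into at most $\kappa'$ arcs. So some component $\alpha$ of $B$ contains an arc $J$ that misses $a$ and meets $\beta$ at least $n/\kappa'$ times.

Let $x$ be a simple closed curve. Let $x^*$ denote a bicorn formed from a component of $x-J$ and a subarc of $J$. If $x$ meets $J$ at most once, let $x^*=x$. Some component of $\beta-J$ meets $e$ at most $\kappa\kappa'/n\leq K^3g$ times. Use it to form $\beta^*$. Then for any choices of $e^*$ and $E^*$,
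\[
i(\beta,a)\leq K,\quad i(a,\beta^*)\leq K,\quad i(\beta^*,e^*)\leq K^3g+1,\quad i(e^*,E^*)\leq K+1 .
\]
By Lemma~\ref{distance}, it remains to choose $E^*$ within bounded distance of a meridian of $H$. If $E$ meets $J$ at most once, then $E^*=E$ will do. So assume it meets $J$ at least twice.

Surger $\alpha$ repeatedly along outermost arcs of the disc bounded by $E$. At each stage keep the half that contains no previously added arc. This gives meridians $\alpha=\alpha_0,\alpha_1,\dots,\alpha_s=E$ of $H$ with the following form \cite[Proposition 2.1]{MM}, \cite{Vo}. We have $\alpha_j=J_j\cup a_j$ with $J_j\subset\alpha$ and $a_j\subset E$, and both are arcs for $0<j<s$. We have $a_0=\emptyset$ and $a_s=E$. The interior of $a_j$ misses the interior of $J_{j-1}$.

Let $j$ be the first index for which $a_j$ meets $J$ at least twice. Form $E^*$ from a component of $E-J$ inside $a_j$. This component does not cross the interior of $J_{j-1}$, and $J$ meets $a_{j-1}$ at most once. So $E^*\cap\alpha_{j-1}$ has a bounded number of components, and $d(E^*,\alpha_{j-1})=O(1)$.
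\end{proof}

\textbf{From now on, assume the distance is at least three and is so large that $\kappa\kappa'>K^3gn$.} A fixed multiple of $\log K$ suffices. Let $\theta=\kappa'/K^2$. Then
\begin{equation}\label{constants}
200\leq Kg\rho\leq\theta\leq n/K^2,\qquad \theta\kappa\geq Kgn\geq200n .
\end{equation}
Define the \emph{weight} of a path by
\[
\ell(p)=h(p)+\theta\,t(p).
\]
Accordingly, we give each line of $B$ weight $1$ and each line of $\beta$ weight $\theta$.

\begin{lemma}\label{square}
Suppose $\delta$ lines of $B$ and $r$ lines of $\beta$ form a grid. Then $\min(\delta,\theta r)=O(n/K)$.
\end{lemma}

\begin{proof}
Assume $\delta\geq2n/K$. Lemma~\ref{grid}, applied to $H'$, gives $r=O(Kn/\kappa')$. So $\theta r=O(n/K)$.
\end{proof}

A \emph{piece} is a taut path of weight at most $n/20$. A piece has height at most $n/20$. By \eqref{constants}, it has width at most $\kappa/200$. By (C3), a lift of a piece to $S$ meets each lift of $E$ at most once. In the same way, a lift to the boundary of the universal cover of $H'$ meets each lift of $\beta$ at most once. The next lemma says that pieces are almost geodesic in $T$.

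\begin{lemma}\label{piece}
Let $p$ be a piece, lifted to $S$. Then $[p]$ has length at least $h(p)-O(n/K)$.
\end{lemma}

\begin{proof}
Since the distance is at least three, $B\cup\beta$ cuts $\Sigma$ into polygons with an even number of sides. There are no bigons. By Euler characteristic, at most $4g-4$ of the polygons are not rectangles. Cut $p$ once at each visit to such a polygon. Call the resulting paths $p_1,\dots,p_k$.

Since $p$ is taut, the part of $p$ between two visits to the same polygon closes up to an essential curve. This curve either crosses $\beta$ or has height at least $\kappa'$. Therefore
\[
k=O\big(g\,(1+t(p)+h(p)/\kappa')\big).
\]

Between consecutive crossings with $B$, a path $p_i$ runs through a row of rectangles. It enters through one line of $B$ and leaves through the opposite one. These two lines are consecutive along a line of $\beta$. By Lemma~\ref{tight}, the path $p_i$ does not backtrack under $f$. So $[p_i]$ crosses exactly $h(p_i)$ midpoints.

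Let $i\neq j$. The paths $p_i$ and $p_j$ cross no common lift of $E$. By Lemma~\ref{overlap}, the geodesic $[p_i]$ and the reverse of $[p_j]$ overlap in length $O(\rho)$.

Now append the geodesics $[p_i]$ one at a time, cancelling as we go. At each stage the reduced path is a concatenation of subpaths of the earlier $[p_i]$. The next geodesic erases some of these subpaths completely and at most one partially. So there are at most $2k$ erasures, each of length $O(\rho)$. By \eqref{constants}, the total loss is
\[
O(k\rho)=O\big(\tfrac1K(\theta+\theta\,t(p)+h(p))\big)=O(n/K).\qedhere
\]
\end{proof}

\section{Main Theorem}\label{maintheorem}

In this section we introduce diagrams for relators and state the Main Lemma. We then derive the results of the introduction from it.

Let $w$ be a relator. A \emph{diagram} for $w$ is a map from a disc $\Delta$ to $M$, together with a finite family $\Gamma$ of disjoint simple closed curves in the interior of $\Delta$. We call these curves \emph{levels}. They cut $\Delta$ into closed \emph{regions}, which we label alternately $H$ and $H'$. The outer region is labeled $H$. We require that each region map into the handlebody that labels it, and that $\bd\Delta$ represent the conjugacy class of $w$. Thus the levels map to $\Sigma$, and $\Gamma$ has a weight $\ell(\Gamma)$.

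Diagrams exist by transversality. A diagram is \emph{minimal} if it has least weight and, subject to that, the fewest levels. In a minimal diagram every level is essential in $\Sigma$. Otherwise we could map the whole disc it bounds into $\Sigma$ and erase it. We may therefore assume that the levels are taut. There is at least one level, since $w$ is nontrivial in $F$.

\begin{lemma}\label{regions}
A minimal diagram has the following properties.
\begin{enumerate}
\item[(a)] Every innermost level has weight at least $n$. In particular, $\ell(\Gamma)\geq n$.
\item[(b)] Let $P$ be an $H$-region other than the outer one. If $P$ is a disc or an annulus, then $\ell(\bd P)\geq2n$.
\item[(c)] There are $O(\ell(\Gamma)/n)$ levels.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{loop}, a level that bounds a disc region labeled $H'$ has height at least $n$. A level that bounds a disc region labeled $H$ has width at least $\kappa$, hence weight at least $200n$. This proves (a) and the disc case of (b).

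Suppose $P$ is an annulus with $\ell(\bd P)<2n$. Then $t(\bd P)\leq\kappa/100$ by \eqref{constants}. So each of the two levels crosses $E$ more than $K$ times. Lift $P$ to $\hh$. The lifted levels are invariant under the same element $c$ of $F$. By (C3), neither of them backtracks in the tree dual to the lifts of $E$. So both follow the axis of $c$ in that tree, and one period of each gives a ladder. It is thin by Lemma~\ref{five}. Its last rung is the translate of its first rung by $c$. Hence the two levels are homotopic in $\Sigma$. Map $P$ into $\Sigma$ by this homotopy and relabel it $H'$. This erases two levels and contradicts minimality.

For (c), note that the regions form the vertices of a tree whose edges are the levels. By (a), this tree has at most $\ell(\Gamma)/n+1$ leaves. So the regions of valence three or more have total valence $O(\ell(\Gamma)/n)$. By (b), there are $O(\ell(\Gamma)/n)$ regions labeled $H$ of valence one or two. Every level borders an $H$-region, so (c) follows.
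\end{proof}

\begin{lemma}[\textbf{Main Lemma}]\label{main lemma}
Let $w$ be a relator, and let $\Gamma$ be the family of levels of a minimal diagram for $w$. Then
\[
w\wedge D\geq\big(1-O(1/K)\big)\,\ell(\Gamma).
\]
\end{lemma}

We prove this in Section~\ref{mainlemma}.

\begin{proof}[Proof of Theorem~\ref{one disc}]
Take $K$ to be a large multiple of $1/\eps$. By Lemma~\ref{product}, the assumption of Section~\ref{scales} holds when the distance is at least $C\log(1/\eps)$. Now combine the Main Lemma with the inequality $\ell(\Gamma)\geq n=\beta\wedge D$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix $K$ so large that the Main Lemma gives $\ell(\Gamma)\leq 1.1\,(w\wedge D)$. Choose $d_0\geq3$ so that distance at least $d_0$ implies $\kappa\kappa'>K^3gn$. By Lemma~\ref{product}, both $K$ and $d_0$ are universal.

Suppose that $w\wedge D<n_0$ for some relator $w$ and some essential disc $D$. Take a minimal diagram for $w$. Then
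\[
n_0\leq n\leq\ell(\Gamma)<1.1\,n_0 .
\]
By Lemma~\ref{regions}(a), there is only one innermost level. So the levels are nested. By Lemma~\ref{regions}(b), the outer region is the only $H$-region. Thus there is a single level $\gamma$. It is homotopic to $w$ in $H$, and it contracts in $H'$. By Lemma~\ref{loop}, we have $h(\gamma)\geq n$.

Each component of $B$ meets $\beta$ at least $n_0$ times, and $n<2n_0$. So $B$ is connected. The group $F$ then acts freely and transitively on the lifts of $B$ to $S$, as it does on the edges of $T$. Hence distinct lifts map to distinct midpoints.

Suppose a lift of $\gamma$ backtracks under $f$. Then an arc of $\gamma-B$ lifts to a path with both ends on one lift of $B$. Close it up along the narrower arc of that lift. This gives a closed curve in $S$ of width at most
\[
t(\gamma)+n/2\leq \ell(\Gamma)/200+n/2<n_0 .
\]
By Lemma~\ref{loop}, this curve contracts in $\Sigma$. That is impossible, because $\gamma$ is taut.

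So $\gamma$ does not backtrack, and $w\wedge D=h(\gamma)\geq n\geq n_0$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyperbolic}]
The group $\pi_1(M)$ is infinite by Corollary~\ref{frei}. Fix a basis of $F$, and let $D$ be a disc dual to one basis element. Give $\Sigma$ the cell structure dual to $B\cup\beta$. Regard each handlebody, up to homotopy, as the mapping cylinder of a cellular map from $\Sigma$ to a graph.

Let $w$ be a relator of word length $k$. Then $w\wedge D\leq k$, so a minimal diagram has weight at most $1.1\,k$. Its levels are homotopic in $\Sigma$ to edge paths of total length at most $1.1\,k$. Push each of these down both mapping cylinders. This uses area at most a constant times $k$, where the constant depends on $M$. What remains of each region has its boundary in one of the two graphs, so it retracts into that graph and needs no area. Thus $\pi_1(M)$ satisfies a linear isoperimetric inequality. It is word-hyperbolic by \cite{Gr}.
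\end{proof}

\section{Main Lemma}\label{mainlemma}

It remains to prove Lemma~\ref{main lemma}. The $H'$-regions will bound the width of $\Gamma$, and the $H$-regions will bound its height. In both cases the points being counted are paired off along strips. We first show that minimality keeps these strips short.

Fix a minimal diagram with taut levels. Cut each level into one or more pieces. Each crossing has weight at most $\theta\leq n/40$. So by Lemma~\ref{regions}(c), we can arrange that the total number of pieces is
\[
N=O(\ell(\Gamma)/n).
\]

A \emph{strip} is a rectangle embedded in a region, with two opposite sides $p$ and $q$ contained in pieces and the rest in the interior of the region. We direct $p$ and $q$ the same way along the strip. Lift the strip to the universal cover of the handlebody that labels the region. Its sides then become paths in the boundary of that cover. Such a path can be lifted further to $\ts$.

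\begin{lemma}\label{exchange}
Let $p$ and $q$ be the sides of a lifted strip. Lift each of them further to $\ts$, in any way. Then the lines of $B$ and $\beta$ that separate $\{p^-,q^-\}$ from $\{p^+,q^+\}$ have total weight $O(n/K)$.
\end{lemma}

\begin{proof}
Let $X$ be the set of these lines. Let $Y$ be the set of lines of $B$ and $\beta$ that separate $\{p^-,p^+\}$ from $\{q^-,q^+\}$. Write $\ell(X)$ and $\ell(Y)$ for their total weights. Let $\sigma^\pm$ be a taut path in $\ts$ from $p^\pm$ to $q^\pm$.

The universal cover of the handlebody is simply connected. So the two ends of the strip are homotopic in the handlebody, rel endpoints, to the projections of $\sigma^-$ and $\sigma^+$. Homotope the map of the region so that the ends follow these paths. The boundary of the strip now maps to a curve that contracts in $\Sigma$. Redefine the map so that the whole strip lies in $\Sigma$, and give the strip the opposite label.

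This is a new diagram for $w$, in which $\sigma^-$ and $\sigma^+$ have replaced $p$ and $q$. By minimality,
\[
0\leq\ell(\sigma^-)+\ell(\sigma^+)-\ell(p)-\ell(q)=2\ell(Y)-2\ell(X).
\]
The equality holds because all four paths are taut, so that a line outside $X\cup Y$ contributes equally to both pairs.

Each line of $X$ crosses each line of $Y$, since the four endpoints lie in the four quadrants they define. Suppose $X$ is nonempty. Then so is $Y$. One of the two sets must consist of lines of $B$ and the other of lines of $\beta$. By Lemma~\ref{square}, we get $\ell(X)=\min(\ell(X),\ell(Y))=O(n/K)$.
\end{proof}

We also need a standard count. Let $P$ be a region whose boundary contains $v$ pieces. Consider disjoint properly embedded arcs in $P$ with endpoints in the interiors of pieces. An arc is \emph{trivial} if it cuts off a disc that meets $\bd P$ within a single piece. Two arcs are \emph{parallel} if they are the two ends of a strip. The surface $P$ is planar and has at most $v+1$ boundary components. By Euler characteristic, the nontrivial arcs fall into $O(v)$ parallel classes.

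\begin{proof}[Proof of Lemma~\ref{main lemma}]
There are two steps.

\textbf{Step 1: Bound the width.} Let $P$ be an $H'$-region. Make its map transverse to a disc in $H'$ bounded by $\beta$. The preimage of the disc contains arcs that pair off the points where $\bd P$ crosses $\beta$. None of these arcs is trivial, because a lifted piece meets each lift of $\beta$ at most once. Over all $H'$-regions, the arcs fall into $O(N)$ classes.

Consider a class of $r+1$ arcs with $r\geq2$. Its two extreme arcs are the ends of a strip. The lifted sides of this strip form a ladder for $H'$ with $r$ steps. Its length is at most $n/10$. If the ladder is not thin, then $r=O(n/\kappa')$ by Lemma~\ref{long}. If it is thin, lift it to $\ts$ and trim its sides slightly. Then $r-1$ lines of $\beta$ separate the initial points of the sides from their terminal points, and Lemma~\ref{exchange} applies. In both cases $\theta(r+1)=O(n/K)$. This bound is also true for $r<2$.

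Every level borders exactly one $H'$-region. Summing over the classes gives
\begin{equation}\label{width}
\theta\,t(\Gamma)=O(Nn/K)=O(\ell(\Gamma)/K).
\end{equation}

\textbf{Step 2: Bound the height.} Let $P$ be an $H$-region. Let $\widehat P$ be the cover of $P$ pulled back from $\hh\to H$. We define an equivariant map $\widehat P\to T$. Send each lifted piece $p$ along the geodesic $[p]$. If $P$ is the outer region, send each lift of $\bd\Delta$ along an axis, or to a fixed vertex. Then $\bd\Delta$ crosses exactly $w\wedge D$ midpoints per period. Since $T$ is contractible, the map extends equivariantly over $\widehat P$. Make it transverse to the midpoints.

The preimage of the midpoints projects to disjoint arcs and closed curves in $P$. Discard the closed curves. Discard also the arcs that end on $\bd\Delta$. These account for at most $w\wedge D$ endpoints on pieces. None of the remaining arcs is trivial, since each $[p]$ is a geodesic. Over all $H$-regions, they fall into $O(N)$ classes.

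Consider a class of $k\geq2$ arcs running between pieces $p$ and $q$. If these are the same piece, first split it in two. Do so at a point whose image lies on $[p]$ between the two ends of the class. Lift $p$ and $q$ along the class, and direct them the same way. Then $[p]$ and $[q]$ traverse a common segment of length at least $k-1$ in the same direction.

Apply Lemma~\ref{overlap}. Either $k=O(\rho)$, or $p$ and $q$ contain the sides of a thin ladder whose end rungs are separated in $\ts$ by $k-O(\rho)$ lines of $B$. In the second case, slide the ends of the class along $p$ and $q$. This gives a strip whose sides are the sides of the ladder. Lemma~\ref{exchange} now shows that $k-O(\rho)=O(n/K)$. By \eqref{constants}, we have $k=O(n/K)$ in both cases.

Every level borders exactly one $H$-region. So the geodesics $[p]$ have total length at most $w\wedge D+O(Nn/K)$. By Lemma~\ref{piece},
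\begin{equation}\label{height}
h(\Gamma)\leq w\wedge D+O(Nn/K)=w\wedge D+O(\ell(\Gamma)/K).
\end{equation}

Adding \eqref{width} and \eqref{height} gives $\ell(\Gamma)\leq w\wedge D+O(\ell(\Gamma)/K)$, as required.
\end{proof}

\end{document}
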